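\documentclass[twoside,10pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}

\title{Negatively curved manifolds in products of hyperbolic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every Hadamard manifold of dimension $n+1$ with pinched negative curvature embeds
quasi-isometrically in a product of $n$ hyperbolic planes. This number is optimal for every such
manifold. The proof produces coordinates on the boundary at infinity in which all balls are
comparable to rectangular boxes. In contrast, no symmetric space of rank $n$ contains all hyperbolic
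groups with $n$-dimensional boundary, even coarsely.
\end{abstract}

\section{Introduction}

Let $X$ be a Hadamard manifold of dimension $n+1\ge 2$ whose sectional curvature lies between two
negative constants. We call such a manifold {\it pinched}, and we ask how many hyperbolic planes are
needed for their product to contain $X$ quasi-isometrically.

Brady and Farb \cite{brfa} embedded the real hyperbolic space $\HH^{n+1}$ in $(\HH^2)^n$ as the set on
which Busemann functions of the factors agree. Foertsch and Schroeder extended this construction to
pinched manifolds \cite{fs1} and then, as the {\it hyperbolic product}, to all proper geodesic
hyperbolic spaces \cite{fs2}. It gives lower bounds for Gromov's {\it hyperbolic rank} \cite{g}. The
hyperbolic rank of a space $Y$ is the supremum of $\dim\partial Z$ over the proper CAT($-1$) spaces $Z$
that embed quasi-isometrically in $Y$. For a symmetric space of noncompact type it equals
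$\dim Y-\mathrm{rank}\,Y$, by Leuzinger \cite{l} and Buyalo and Schroeder \cite{bus}. Hence at least
$n$ planes are needed for $X$.

These results give the largest possible dimension, but they do not say which spaces of that dimension
occur. Hyperbolic products of rescaled planes yield only the metrics
$dt^2+\sum e^{2\lambda_it}dy_i^2$. We show that all pinched manifolds occur.

\begin{theorem}\label{theo-main}
A pinched Hadamard manifold of dimension $n+1$ embeds quasi-isometrically in $(\HH^2)^m$ if and only
if $m\ge n$.
\end{theorem}

No symmetry is assumed, and the pinching constant is arbitrary. For example, the complex hyperbolic
plane embeds in $\HH^2\times\HH^2\times\HH^2$. The exact numbers of planes for the complex and
quaternionic hyperbolic $k$-spaces and the Cayley plane are $2k-1$, $4k-1$ and $15$. For these spaces,
and for universal covers of closed negatively curved manifolds, the best earlier bound known to us is
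$n+1$. It comes from the theorem of Buyalo, Dranishnikov and Schroeder \cite{buds} that a hyperbolic
group with $n$-dimensional boundary embeds quasi-isometrically in a product of $n+1$ binary trees.

The construction also uniformizes the boundary at infinity. A {\it box} is a product $P\subset\R^n$ of
bounded open intervals, and $CP$ denotes the concentric box with sides $C$ times as long.

\begin{theorem}\label{theo-box}
Let $X$ be a pinched Hadamard manifold of dimension $n+1$, and give $\partial X$ a visual metric. Every
point of $\partial X$ has an open neighborhood $\Omega$ with a topological embedding
$u:\Omega\to\R^n$ and a constant $C$ such that for every ball $B\subset\Omega$ there is a box $P$ with
\begin{displaymath}
P\;\subset\;u(B)\;\subset\;CP .
\end{displaymath}
\end{theorem}

For general hyperbolic groups the last factor in \cite{buds} cannot be saved, however large the
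dimension of the target is allowed to be.

\begin{theorem}\label{theo-groups}
Let $Y$ be a symmetric space of noncompact type of rank at most $n$. Then there is a hyperbolic group
$G$ with $\dim\partial G=n$ that admits no coarse embedding in $Y$.
\end{theorem}

\begin{remark}
\begin{description}
\item[i)] A product of pinched manifolds $X_j$ has hyperbolic rank $\sum(\dim X_j-1)$ by \cite{fs1}.
By Theorem \ref{theo-main}, this is also the least $m$ for which the product embeds
quasi-isometrically in $(\HH^2)^m$.
\item[ii)] Bensaid and Nguyen \cite{ben} embedded $(\HH^2)^m$ quasi-isometrically in every symmetric
space of noncompact type of rank $m$. So every such space of rank $n$ contains all pinched manifolds of
dimension $n+1$. By \cite{buds} and Theorem \ref{theo-groups}, a symmetric space of noncompact type
contains all hyperbolic groups with $n$-dimensional boundary if and only if its rank is at least $n+1$.
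\item[iii)] The boxes in Theorem \ref{theo-box} cannot in general be cubes. For complex hyperbolic
spaces this would contradict Pansu's computation of the conformal dimension \cite{p}.
\item[iv)] Our iteration follows Nash \cite{n} in changing a metric by one square of a differential at
a time. In place of his corrugations we insert cylinders along hypersurfaces. Theorem
\ref{theo-groups} is known in rank one from Bourdon's buildings \cite{bo}, \cite{hmt}. We keep the idea
of using buildings of large thickness and combine it with a volume contracting map, a device used for
instance in \cite{kam}.
\item[v)] We do not decide whether every hyperbolic group with boundary $S^n$ embeds in $(\HH^2)^n$, or
whether a symmetric space of rank less than $n$ can contain all pinched manifolds of dimension $n+1$.
\end{description}
\end{remark}

{\it Outline of the paper:} \\
We construct coordinates $u_1,\dots,u_n$ on pieces of distance spheres of $X$ whose level sets meet at
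angles bounded from below. The embedding is given by the points $(u_i,|du_i|)$ of the upper half plane.
Section \ref{sec-prelim} introduces such coordinates. In Section \ref{sec-graft} we adapt them to a
distortion of the metric by a factor $M$, at the cost of passing to a scale that is finer by a power of
$\log M$. Between two spheres at distance $T$ this cost is polynomial in $T$, while the curvature
provides an expansion that is exponential in $T$. This gives Theorem \ref{theo-main} in Section
\ref{sec-embedding} and Theorem \ref{theo-box} in Section \ref{sec-boundary}. Section \ref{sec-groups}
is independent of the others and proves Theorem \ref{theo-groups}.

\section{Preliminaries}\label{sec-prelim}

The dimension $n$ is fixed, and all constants may depend on it. The letters $c$ and $C$ denote positive
constants that may change from line to line.

\subsection{Systems of coordinates}

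A {\it metric} on a manifold is a continuous Riemannian metric. We write $g\approx_Cg'$ if
$C^{-2}g\le g'\le C^2g$. Let $\Sigma$ be an $n$-manifold with a metric $g$ and a torsion free connection
$\nabla$, which need not be related to $g$. On subsets of $\R^n$ we use the flat connection.

\begin{definition}
A $C^2$ map $u:\Sigma\to\R^n$ is a $(\theta,\kappa)$-system for $g$, where $\theta,\kappa>0$, if at
every point and for every $i$ we have $du_i\neq0$ and
\begin{displaymath}
|du_1\wedge\dots\wedge du_n|_g\;\ge\;\theta\prod_j|du_j|_g , \hspace{1cm}
|\nabla du_i|_g\;\le\;\kappa\,|du_i|_g .
\end{displaymath}
\end{definition}

\begin{remark}\label{rem-systems}
Let $u$ be a $(\theta,\kappa)$-system for $g$.
\begin{description}
\item[i)] If $g'\approx_CK^2g$ for a constant $K$, then $u$ is a $(C^{-2n}\theta,C^3\kappa/K)$-system
for $g'$.
\item[ii)] Changing $\nabla$ by a tensor of norm at most $\eta$ increases $\kappa$ by at most $\eta$.
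\item[iii)] In an orthonormal frame, the matrix with rows $du_i/|du_i|$ and its inverse are bounded in
terms of $\theta$. Conversely, if a matrix with rows $du_i/\rho_i$, $\rho_i>0$, and its inverse are
bounded by $C$, then $|du_i|$ is comparable to $\rho_i$ and the first inequality of the definition
holds with $\theta=\theta(C)$.
\end{description}
\end{remark}

\begin{definition}
A chart $y$ centered at $p\in\Sigma$ is $R$-flat for $g$ if it maps an open subset of $\Sigma$ onto
$\{|y|<R\}$, if $g\approx_2\sum dy_j^2$, and if the Christoffel tensor of $\nabla$ has Euclidean norm at
most $1/R$. It is $R$-flat for $(g,g')$ if moreover $g'\approx_2\gamma$ for a metric $\gamma$ with
constant coefficients.
\end{definition}

In an $R$-flat chart with $R\ge1$, a $(\theta,1)$-system satisfies
\begin{equation}\label{eq-harnack}
|\partial^2u_i|\;\le\;C|\partial u_i| .
\end{equation}
So $|du_i|$ changes by a bounded factor over a bounded distance.

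\begin{lemma}\label{lemma-degree}
Let $u,u':\Sigma\to\R^n$ be local diffeomorphisms that agree outside a compact subset of the interior
of a closed coordinate ball $B$. If $u$ is injective, then so is $u'$.
\end{lemma}
{\bf Proof:} The two Jacobians have the same constant sign on $B$, and the two maps have the same degree
over each point outside $u(\partial B)$. Hence $u'|_B$ takes each value in $u(\mathrm{int}\,B)$ exactly
once, and it takes no value outside $u(B)$. Since $u'$ is open, it maps $\mathrm{int}\,B$ bijectively
onto $u(\mathrm{int}\,B)$. \hfill$\Box$

\subsection{Distance spheres}

Let $X$ be pinched. The Ricci flow, run for a short time, gives a bilipschitz equivalent metric all of
whose covariant derivatives of curvature are bounded \cite{sh}. It changes the sectional curvature bounds
arbitrarily little \cite{kav}. We replace the metric of $X$ by such a metric, scaled to have curvature
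at most $-1$.

In polar coordinates about $o\in X$ the metric is $dt^2+g_t$ on $S^n\times(0,\infty)$. Let $\nabla^t$ be
the Levi-Civita connection of $g_t$.

\begin{lemma}\label{lemma-spheres}
The following hold for $t\ge1$ and $T\ge0$, with constants independent of $o$ and $t$.
\begin{description}
\item[i)] $e^{2T}g_t\le g_{t+T}\le e^{2bT}g_t$ for a constant $b$.
\item[ii)] Each point of $S^n$ is the center of a chart of a fixed radius $r_1$ in which
$g_t\approx_2\sum dy_j^2$ and the Christoffel symbols of $\nabla^t$ are bounded.
\item[iii)] $|\nabla^{t+T}-\nabla^t|_{g_t}\le C(T)$.
\end{description}
\end{lemma}
{\bf Proof:} Let $H$ be the Hessian of $t=d(o,\cdot)$ and let $\nu=\partial_t$. By comparison,
$1\le H\le b$ on $\nu^\perp$ for $t\ge1$. Since $\partial_tg_t=2H$, this gives $i)$. It also shows that in
normal coordinates of $X$ the spheres are graphs with bounded second derivatives over discs of a fixed
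radius. This gives $ii)$.

Let $J=\nabla H$, computed in $X$. Differentiating $|dt|^2=1$ three times and commuting derivatives, we
get
\begin{displaymath}
\nabla_\nu J\;=\;-J(H\cdot,\cdot,\cdot)-J(\cdot,H\cdot,\cdot)-J(\cdot,\cdot,H\cdot)+O(1).
\end{displaymath}
The last term involves only $H$, the curvature and its first derivative. As $H\nu=0$ and
$J(\nu,\nu,\nu)=0$, it follows that $\langle\nabla_\nu J,J\rangle\le-|J|^2+C|J|$. Normal coordinates at
$o$ show that $J$ is bounded for $t=1$. Hence it is bounded for $t\ge1$. Therefore $\nabla^t\partial_tg_t$
is bounded with respect to $g_t$, and so is the tensor $\partial_t\nabla^t$. Integration and $i)$ give
$iii)$. \hfill$\Box$

\section{Changing the metric}\label{sec-graft}

We first work on an open ball $B\subset\R^n$ with a {\it diagonal metric} $\gamma=\sum a_j^2dy_j^2$,
whose coefficients $a_j$ are positive $C^2$ functions. We write $y=(z,t)$ with $t=y_n$. The {\it
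normalized coordinates} at $p$ are $a_j(p)(y_j-p_j)$.

Our aim is to cut $B$ along a hyperplane and insert a long cylinder, on which the map will move with a
velocity $w\in\R^n$. This velocity has to be transverse to the image of the hyperplane and almost
constant. The next lemma modifies the map so that such a $w$ exists. Distances and norms in it refer to
$\gamma$.

\begin{lemma}\label{lemma-prepare}
For every $\theta$ there are positive constants $r,\kappa_0,\theta_1,c,C$ with the following property.
Assume $|d\log a_j|\le\kappa_0$ for all $j$. Let $A$ be a compact subset of a hyperplane $S=\{t=l\}$
whose $r$-neighborhood $N$ is relatively compact in $B$. Let $u$ be a $(\theta,\kappa_0)$-system and let
$0<\mu\le1/4$. Then there are $C^2$ maps $v,w:B\to\R^n$, with $v-u$ and $w$ supported in $N$, such that
\begin{description}
\item[i)] $v$ is a $(\theta_1,C\log\frac1\mu)$-system, $|v_i-u_i|\le C|du_i|$ and
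$c\mu|du_i|\le|dv_i|\le C|du_i|$,
\item[ii)] $|w_i|\le C\mu|du_i|$ and $|dw_i|+|\nabla dw_i|\le C\mu|dv_i|$,
\item[iii)] the vector field $W=(dv)^{-1}w$ satisfies $|W|\le C$ everywhere, and $a_n\,dt(W)\ge c$ on the
$c$-neighborhood of $A$.
\end{description}
\end{lemma}
{\bf Proof:} Put $\rho_i=|du_i|$ and $\delta=1/(5n)$. We choose constants
$r_0,\eps_1,\eps_2,r,\kappa_0$ in this order, depending only on $\theta$, with
$\eps_2<\eps_1<\delta$. A function, vector field or map is called {\it controlled} if its first and second
derivatives in normalized coordinates are bounded in terms of $\theta$.

{\it Step 1: A union of boxes.} For $q$ within distance $r/2$ of $A$ put
\begin{displaymath}
\xi^q_i\;=\;\frac{u_i-u_i(q)}{\rho_i(q)} .
\end{displaymath}
Taking $\kappa_0$ small makes $\gamma$ as close to constant as we like on the ball $B(q,3r_0)$. It also
makes $\xi^q$, in normalized coordinates, as $C^2$-close as we like to a linear map with unit rows and
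determinant at least $\theta$ in absolute value. Choose $r_0$ so that $\|\xi^q\|_\infty\ge5$ on
$B(q,3r_0)\setminus B(q,r_0)$. A function of $\xi^q$ supported in $\{\|\xi^q\|_\infty\le4\}$ will be
regarded as a function on $B$ supported in $B(q,r_0)$.

Let $Q$ be a maximal $\delta$-separated set of points of $S$ within distance $r/2$ of $A$. A {\it wall}
of type $i$ is a triple $\alpha=(q,i,\sigma)$ with $q\in Q$ and $\sigma=\pm1$. For each wall we choose
$c_\alpha\in[1,1+\delta]$ and put
\begin{displaymath}
s_\alpha\;=\;\sigma\xi_i^q-c_\alpha .
\end{displaymath}
The condition $|s_\alpha|\le3\eps_1$ describes an interval of values of $u_i$. Each $q$ has a bounded
number of points of $Q$ within distance $2r_0$. If $\eps_1$ is small, we can therefore choose the
$c_\alpha$ one after another so that these intervals are disjoint for distinct walls of the same type
whose centers are within distance $2r_0$. Then the sets
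\begin{displaymath}
N_\alpha\;=\;\{|s_\alpha|\le3\eps_1,\ \|\xi^q\|_\infty\le4\}\;\subset\;B(q,r_0)
\end{displaymath}
belonging to the walls of any one type are pairwise disjoint. The {\it core} of $\alpha$ is the subset of
$N_\alpha$ where $|s_\alpha|\le\eps_2/2$ and $\|\xi^q\|_\infty\le2$.

Fix a smooth function $\beta$ equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[\frac12,\infty)$, with
$\beta'<0$ in between. Define controlled functions
\begin{displaymath}
b_q\;=\;\prod_{i,\sigma}\beta\big(s_{(q,i,\sigma)}/\eps_2\big),\hspace{1cm}F\;=\;\sum_{q\in Q}b_q ,
\end{displaymath}
and write $dF=\sum F_i\,du_i$. Then
\begin{equation}\label{eq-sign}
\begin{array}{l}
F_i=0\ \mbox{ outside the cores of type } i,\\
\sigma F_i\le0\ \mbox{ on the core of }(q,i,\sigma).
\end{array}
\end{equation}
At any point, at most one $b_q$ contributes to $F_i$. Where $\frac14\le F\le\frac34$, some $b_q$ lies in
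$[c,\frac34]$, so one of its factors is bounded away from $0$ and $1$. Thus
\begin{equation}\label{eq-regular}
\sum_i\rho_i|F_i|\ge c\quad\mbox{and}\quad|dF|\ge c\hspace{1cm}\mbox{where }\ \tfrac14\le F\le\tfrac34 .
\end{equation}

{\it Step 2: Moving $S$ to a level set of $F$.} Let $y$ be within distance $r/4$ of $A$, with $t(y)>l$ and
$\frac14\le F(y)\le\frac34$. At $y$ write $a_ndt=\sum\nu_i\,du_i/\rho_i$, and choose $j$ with $|\nu_j|$
maximal. We claim that $\nu_jF_j(y)\le0$.

Otherwise $y$ lies in the support of some $b_q$ and in the core of a wall $(q,j,\sigma)$ with
$\sigma\nu_j<0$. Then $\nu_j\xi^q_j(y)<0$ and $\|\xi^q(y)\|_\infty\le1+2\delta$. Up to errors that tend to
zero with $\kappa_0$, the hyperplane $S$ is $\{\sum\nu_i\xi^q_i=0\}$, and the $\ell^\infty$-distance of $y$
from it in the coordinates $\xi^q$ is
\begin{displaymath}
\frac{\sum\nu_i\xi^q_i(y)}{\sum|\nu_i|}\;\le\;(1+2\delta)\Big(1-\frac1n\Big)\;\le\;1-3\delta .
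\end{displaymath}
Since $Q$ is $\delta$-dense, some $q'\in Q$ has $\|\xi^{q'}(y)\|_\infty<1-\delta$. Then $b_{q'}(y)=1$,
which contradicts $F(y)\le\frac34$. This proves the claim.

The vector $\mathrm{sign}(\nu_j)\rho_j\,\partial/\partial u_j$ is bounded, and on it we have $a_ndt\ge c$ and
$dF\le0$. By (\ref{eq-regular}), adding a small multiple of the unit vector in the direction
$-\mathrm{grad}\,F$ gives a vector on which $a_ndt\ge c$ and $dF\le-c$. Extended as a constant vector
field, it satisfies such inequalities on a ball of fixed radius. At all other points we use
$\partial_t/a_n$. Note that $F\ge1$ on $S$ in the region considered. A partition of unity now gives a
smooth, bounded, controlled vector field $V$ on the $r/5$-neighborhood of $A$ with
\begin{displaymath}
a_ndt(V)\ge c\ \mbox{ everywhere},\hspace{0.8cm}
dF(V)\le-c\ \mbox{ on }\{t\ge l,\ \tfrac13\le F\le\tfrac23\}.
\end{displaymath}
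None of these bounds depends on $r$.

The function $F$ vanishes beyond distance $r_0$ from $S$. So the forward flow line of $V$ from a point
$p\in S$ with $d(p,A)<3$ crosses $\{F=\frac12\}$ exactly once, at a time $h(p)\le T_0=T_0(\theta)$. We take
$r$ so large that these flow lines exist for times $|s|\le3T_0$. By the implicit function theorem $h$ is
controlled. Since $t$ increases along $V$ at a definite rate, $(p,s)$ are controlled coordinates with
controlled inverse.

Let $\chi:S\to[0,1]$ be controlled, equal to $1$ within distance $1$ of $A$ and to $0$ beyond distance
$2$. Let $\beta_0$ be smooth and supported in $(-3,3)$, with $\beta_0(0)=1$ and $|\beta_0'|\le\frac12$. Put
\begin{displaymath}
\Phi(p,s)\;=\;\big(p,\ s+\chi(p)h(p)\beta_0(s/T_0)\big),
\end{displaymath}
and extend $\Phi$ by the identity. Then $\Phi$ and $\Phi^{-1}$ are controlled diffeomorphisms with bounded
displacement. At points of $S$ within distance $1$ of $A$ we have
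\begin{equation}\label{eq-phi}
F\circ\Phi=\tfrac12,\hspace{1cm}d(F\circ\Phi)=-\lambda\,a_ndt\quad\mbox{with }\ c\le\lambda\le C .
\end{equation}

{\it Step 3: Compressing at the walls.} This is the only step that involves $\mu$. Let
$m=2\eps_2^{-1}\log\frac1\mu$, and for $s\in\R$ and $p\ge0$ put
\begin{displaymath}
\psi(s,p)\;=\;\mu s+\frac{1-\mu}{m}\,\log\frac{1+e^{m(s-p)}}{1+e^{-m(s+p)}} .
\end{displaymath}
Then $\psi(s,0)=s$. With $\ell(x)=(1+e^{-x})^{-1}$ we have
\begin{displaymath}
\psi_s\;=\;\mu+(1-\mu)\big[\ell(m(s-p))+\ell(-m(s+p))\big].
\end{displaymath}
Hence $\mu\le\psi_s\le1$ and $|\psi_p|\le\psi_s$. Since $0\le\ell'\le\ell$, all second derivatives of $\psi$
are bounded by $m\psi_s$. If $p=\eps_2$ and $|s|\le\eps_2/2$, then $\psi_s\le3\mu$.

For each wall choose smooth functions $\eta_\alpha,\zeta_\alpha$ of $\xi^q$ with values in $[0,1]$ and
support in $N_\alpha$. We require $\eta_\alpha=1$ near $\{|s_\alpha|\le\eps_1,\ \|\xi^q\|_\infty\le2\}$ and
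$\zeta_\alpha=1$ near the support of $\eta_\alpha$. Their derivatives can be bounded in terms of $\eps_1$.
Summing over the walls $\alpha=(q,i,\sigma)$ of type $i$, put
\begin{displaymath}
U_i=u_i+\sum_\alpha\sigma\rho_i(q)\big[\psi(s_\alpha,\eps_2\eta_\alpha)-s_\alpha\big],\hspace{0.8cm}
\omega_i=\mu\sum_\alpha\sigma\rho_i(q)\zeta_\alpha .
\end{displaymath}
The summands have disjoint supports, and $\sigma\rho_i(q)\,ds_\alpha=du_i$. Therefore
\begin{displaymath}
dU_i=\lambda_i(du_i+e_i),\hspace{0.6cm}|e_i|\le C(\eps_1)\,\eps_2\rho_i,\hspace{0.6cm}
|\nabla dU_i|\le Cm\lambda_i\rho_i ,
\end{displaymath}
where $\lambda_i=\psi_s(s_\alpha,\eps_2\eta_\alpha)$ on $N_\alpha$ and $\lambda_i=1$ elsewhere. We choose
$\eps_2$ so small that the matrix with rows $(du_i+e_i)/\rho_i$ has bounded inverse. This choice does not
involve the constants of Step 2. Now $U$ satisfies $i)$ in place of $v$.

Clearly $|\omega_i|\le C\mu\rho_i$. The first and second derivatives of $\omega_i$ obey the same bound, and
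they vanish where $\lambda_i\ne1$. So $U$ and $\omega$ satisfy $ii)$. The vector field $W_0=(dU)^{-1}\omega$
is bounded, because $(du_i+e_i)(W_0)=\omega_i/\lambda_i$. On the core of $(q,i,\sigma)$ we have $e_i=0$,
$\lambda_i\le3\mu$ and $\zeta_\alpha=1$, and hence $\sigma\,du_i(W_0)\ge\rho_i(q)/3$. By (\ref{eq-sign}) and
(\ref{eq-regular}),
\begin{equation}\label{eq-transverse}
dF(W_0)\;\le\;-\tfrac14\sum_i\rho_i|F_i|\;\le\;-c\hspace{1cm}\mbox{where }\ \tfrac14\le F\le\tfrac34 .
\end{equation}

Finally let $v=U\circ\Phi$ and $w=\omega\circ\Phi$. Properties $i)$ and $ii)$ persist, since
$\Phi^{\pm1}$ are controlled and $\rho_i\circ\Phi$ is comparable to $\rho_i$. The field $W$ is the pullback of
$W_0$ by $\Phi$. By (\ref{eq-transverse}) we have $d(F\circ\Phi)(W)\le-c$ near $A$. As $F\circ\Phi$ is
controlled and $W$ is bounded, (\ref{eq-phi}) gives $iii)$. \hfill$\Box$ \\

We now insert the cylinders. It is essential that the constant $\theta_2$ below does not depend on $M$.

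\begin{lemma}\label{lemma-graft}
For every $\theta$ there are $\kappa_0,\theta_2>0$ and $C\ge2$, and for every $M\ge C$ there is $\eta>0$,
with the following property. Let $\gamma\le\gamma'$ be diagonal metrics on $B$ whose coefficients lie in
$[C,M]$ and have first and second partial derivatives bounded by $\eta$. Assume that they differ in only one
coefficient, and only on a compact set $E$ whose closed Euclidean $1$-neighborhood $E'$ lies in $B$. Let $u$
be a $(\theta,\kappa_0)$-system for $\gamma$.

Then there is a $(\theta_2,C\log M)$-system $u'$ for $\gamma'$ that equals $u$ outside $E'$. For every $y$
there is a point $y^*$ with $|y^*-y|\le1$ such that, with $\rho_i=|du_i(y^*)|_\gamma$,
\begin{displaymath}
|u_i'(y)-u_i(y^*)|\le C\rho_i,\hspace{1cm}C^{-1}M^{-2}\rho_i\le|du'_i(y)|_{\gamma'}\le C\rho_i .
\end{displaymath}
\end{lemma}
{\bf Proof:} We may assume that the last coefficient changes, from $a$ to $a'$. For $l\in\Z$ let $A_l$ be the
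projection of $E\cap\{|t-l|\le\frac12\}$ to $\{t=l\}$. Apply Lemma \ref{lemma-prepare} to each $A_l$ with
$\mu=M^{-2}$. We keep the constants $r$ and $c\le1$ of that lemma. If all coefficients exceed $4r$, the
modifications take place within Euclidean distance $\frac14$ of $A_l$. So they have disjoint supports in $E'$
and combine to one pair $v,w$.

Fix a smooth convex function $\varphi$ with $\varphi(s)=0$ for $s\le-c/2$ and $\varphi(s)=s$ for $s\ge c/2$.
For $y=(z,t)$ in the slab $|t-l|\le\frac12$ put
\begin{displaymath}
s=a'(y)(t-l),\hspace{0.6cm}D=\tfrac12\big(a'(y)-a(y)\big),\hspace{0.6cm}
\tau=\varphi(s+D)-\varphi(s-D)-D,
\end{displaymath}
and define
\begin{displaymath}
\Pi(y)=\Big(z,\ l+\frac{s-\tau}{a(y)}\Big),\hspace{1cm}u'=v\circ\Pi+\tau\cdot(w\circ\Pi).
\end{displaymath}
Regard $\tau$ as a function of $s$ and $D$. Then $0\le\tau_s\le1$ and $|\tau|\le D\le M$, and $\tau=\pm D$ for
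$\pm s\ge D+c/2$. It follows that $\Pi$ maps each slab into itself. Near a boundary hyperplane $\{t=t_0\}$ of a
slab, its last coordinate is $t_0+(a'/a)(t-t_0)$ on both sides, and $w\circ\Pi=0$ there. Hence $u'$ is $C^2$.
Outside $E$ we have $\tau=0$ and $\Pi(y)=y$, so $u'=v$. If $\tau_s\ne0$, then $y\in E$ and $|s-\tau|\le c/2$,
so $\Pi(y)$ lies in the $c$-neighborhood of $A_l$.

Put $y^*=\Pi(y)$. We use normalized coordinates $\hat y$ for $\gamma'$ at $y$, and normalized coordinates for
$\gamma$ at $y^*$. Then
\begin{displaymath}
d\tau=\tau_s\,d\hat y_n+o(1),\hspace{1cm}d\Pi=\mathrm{diag}(1,\dots,1,1-\tau_s)+o(1),
\end{displaymath}
where $o(1)$ tends to zero uniformly as $\eta\to0$ with $M$ fixed. For small $\eta$, the second derivatives of
$\tau$ and $\Pi$ are bounded in terms of $\theta$. We have
\begin{displaymath}
du_i'\;=\;dv_i\circ(d\Pi+W\otimes d\tau)\;+\;\tau\,dw_i\circ d\Pi .
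\end{displaymath}
The matrix in parentheses is bounded, and its determinant is
\begin{displaymath}
1-\tau_s+\tau_s\,a\,dt(W)+o(1)\;\ge\;c/2 .
\end{displaymath}
The remaining term is $O(M\mu)|dv_i|=O(M^{-1})|dv_i|$, which is negligible if the lower bound for $M$ is
large. By Remark \ref{rem-systems} $iii)$, $|du'_i(y)|$ is comparable to $|dv_i(y^*)|$, and $u'$ satisfies the
first inequality for a system with a constant $\theta_2(\theta)$. Differentiating again gives
\begin{displaymath}
|\nabla du'_i|\;\le\;C\Big(|\nabla dv_i|+|dv_i|+|w_i|+M|dw_i|+M|\nabla dw_i|\Big)\;\le\;C\log M\;|dv_i| .
\end{displaymath}
The other estimates follow from Lemma \ref{lemma-prepare} $i)$ and $ii)$. \hfill$\Box$ \\

A bounded number of these steps suffices for any change of metric that is almost constant on large charts.

\begin{proposition}\label{prop-change}
There is $N=N(n)$ with the following property. For every $\theta$ there are $\theta'>0$ and $C$, and for every
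$M\ge2$ there is $R$, such that the following holds. Let $g,g'$ be metrics on $(\Sigma,\nabla)$ with
\begin{displaymath}
(C\log M)^{2N}g\;\le\;g'\;\le\;M^2g .
\end{displaymath}
Let $\Sigma'\subset\Sigma$ be a compact set each of whose points is the center of an $R$-flat chart for
$(g,g')$. Let $u$ be an injective $(\theta,1)$-system for $g$. Then there is an injective $C^2$ map
$u':\Sigma\to\R^n$ which on $\Sigma'$ is a $(\theta',1)$-system for $g'$ and satisfies
\begin{displaymath}
|u_i'-u_i|\le C|du_i|_g,\hspace{1cm}R^{-1}|du_i|_g\le|du_i'|_{g'}\le|du_i|_g .
\end{displaymath}
\end{proposition}
{\bf Proof:} Choose a maximal set of points $p_\alpha\in\Sigma'$ with mutual $g$-distances at least $R/100$. In
the chart at $p_\alpha$ let $B_\alpha=\{|y|\le R/20\}$ and $\chi_\alpha=\chi(y/R)$. Here $\chi$ is a fixed
smooth function with values in $[0,1]$, equal to $1$ on $\{|y|\le1/50\}$ and supported in $\{|y|\le1/40\}$. The
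sets $\{\chi_\alpha=1\}$ cover $\Sigma'$.

If $B_\beta$ meets $B_\alpha$, then $p_\beta$ lies in the chart at $p_\alpha$. Such centers are
$R/200$-separated in that chart, so their number is bounded in terms of $n$. We can therefore color the
$B_\alpha$ with $L=L(n)$ colors so that balls of the same color are disjoint.

Let $N=nL+1$, $K=C\log M$ and $g''=K^{-2N}g'$, so that $g\le g''\le M^2g$. For $0\le k\le L$ let $s_k$ be the
sum of the $\chi_\alpha$ of color at most $k$, and put
\begin{displaymath}
h_k\;=\;g+s_kg'' .
\end{displaymath}
We pass from a system for $K^{2n(k-1)}h_{k-1}$ to one for $K^{2nk}h_k$ by working separately in each ball
$B_\alpha$ of color $k$.

After a rotation of the chart, $g''\approx_2\sum m_i^2dy_i^2$ with constants $m_i\le4M$. For $0\le j\le n$ let
\begin{displaymath}
\gamma_j\;=\;\sum_{i\le j}(1+s_km_i^2)\,dy_i^2+\sum_{i>j}(1+s_{k-1}m_i^2)\,dy_i^2 .
\end{displaymath}
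Then $\gamma_0\approx_2h_{k-1}$ and $\gamma_n\approx_2h_k$. For $j=1,\dots,n$ in turn, we multiply the current
metric by $K^2$ and apply Lemma \ref{lemma-graft} to
\begin{displaymath}
K^{2(n(k-1)+j)}\gamma_{j-1}\;\le\;K^{2(n(k-1)+j)}\gamma_j .
\end{displaymath}

We check the hypotheses of that lemma. There are $nL$ steps in all. By Lemma \ref{lemma-graft} and Remark
\ref{rem-systems} $i)$, the successive values of the first parameter of the system depend only on $\theta$.
All coefficients lie between $K$ and $M_1=5LMK^{nL}$. After each step the second parameter is at most
$C_1\log M_1$, where $C_1$ depends only on $\theta$. Multiplying the metric by $K^2$ divides it by $K$. Now
$(\log M_1)/K\to0$ as $C\to\infty$, uniformly in $M\ge2$. So for large $C$ the bounds required of the second
parameter and of the coefficients hold at every step. We then choose $R$ large in terms of $M$. The first and
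second derivatives of $s_k$ on $B_\alpha$ are $O(1/R)$, which gives the required bound $\eta$. The difference
between $\nabla$ and the flat connection is likewise negligible in all the metrics used.

The resulting map $u'$ is injective by Lemma \ref{lemma-degree}. On $\Sigma'$ we have $g''\le h_L\le(L+1)g''$,
so $g'$ is comparable to $K^2\cdot K^{2nL}h_L$. Hence $u'$ is a $(\theta',1)$-system for $g'$ there.

Given $y\in\Sigma'$, follow the points $y^*$ back through the $nL$ steps. We reach a point $\bar y$ within
$g$-distance $2nL$ of $y$. Along this chain each step multiplies $|du_i|$ by a factor between $c(M)$ and
$C_1/K\le\frac12$. It changes the value of $u_i$ by at most $C_1$ times the current $|du_i|$. This gives the
stated estimates with $u$ evaluated at $\bar y$, and with a factor $O(1/K)$ to spare in the last one. By
(\ref{eq-harnack}) we may replace $\bar y$ by $y$, provided $C$ and then $R$ are large enough. \hfill$\Box$ \\

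Repeated use of Proposition \ref{prop-change} would let $\theta$ tend to zero. The proposition itself repairs
this. Let $\theta_*$ be the value of $\theta'$ for $\theta=1$. It depends only on $n$.

\begin{corollary}\label{cor-repair}
For all $\theta,\delta>0$ there are $\Lambda_0\ge1$ and $c>0$ with the following property. Let $\nabla$ be the
Levi-Civita connection of a smooth metric $g$ on $\Sigma$. Let each point of a compact set $\Sigma'$ be the
center of a $1$-flat chart for $g$, and let $u$ be an injective $(\theta,1)$-system for $g$. Then there is an
injective $C^2$ map $u'$ which on $\Sigma'$ is a $(\theta_*,1)$-system for $\Lambda_0^2g$ and satisfies
\begin{displaymath}
|u_i'-u_i|\le\delta|du_i|_g,\hspace{1cm}c|du_i|_g\le|du'_i|_{\Lambda_0^2g}\le\delta|du_i|_g .
\end{displaymath}
\end{corollary}
{\bf Proof:} Let $h=\sum du_i^2/|du_i|_g^2$. Then $h\approx_Dg$ with $D=D(\theta)$, and the $du_i$ are
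orthogonal for $h$. So $u$ is a $(1,1)$-system for $\lambda^2h$ whenever $\lambda\ge D^3$. Let $C$ be the
constant of Proposition \ref{prop-change} for $\theta=1$, and choose $M$ with $M/D^2\ge(C\log M)^N$. The metrics
$\lambda^2h$ and $(\lambda M/D)^2g$ then satisfy the inequalities of the proposition.

In a $1$-flat chart the coefficients of $g$ and $h$ are Lipschitz, with constants depending only on $\theta$.
Make a linear change of coordinates so that $\lambda^2h$ is Euclidean at the center, and restrict to the ball of
radius $R$. For large $\lambda$ this is an $R$-flat chart for the pair. Since
$|du_i|_{\lambda^2h}=|du_i|_g/\lambda$, the proposition gives the claim for large $\lambda$, with
$\Lambda_0=\lambda M/D$. \hfill$\Box$

\section{The embedding}\label{sec-embedding}

We use the notation of Lemma \ref{lemma-spheres}. Fix $o\in X$ and $p\in S^n$. Let $\Omega(s)$ be the open
$g_1$-ball about $p$ of radius $(1+s)r_1/8$. Put $\Omega_k=\Omega(3^{-k})$, and let $D$ be the closure of
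$\Omega(0)$. For constants $T\ge2$ and $\Lambda$ put
\begin{displaymath}
t_k=1+kT,\hspace{1cm}G_k=\Lambda^2g_{t_k},\hspace{1cm}k\ge0 .
\end{displaymath}
Let $\theta$ be the minimum of $4^{-n}$ and of the value $\theta'$ that Proposition \ref{prop-change} assigns to
$\theta_*$.

\begin{proposition}\label{prop-tower}
For every $\eps>0$ there are $T,\Lambda$ and $c>0$, independent of $o$ and $p$, and injective
$(\theta,1)$-systems $u^k:\Omega_k\to\R^n$ for $G_k$ and $\nabla^{t_k}$, such that the functions
$\rho_i^k=|du_i^k|_{G_k}$ satisfy
\begin{equation}\label{eq-tower}
|u_i^{k+1}-u_i^k|\le\eps\rho_i^k,\hspace{1cm}c\rho_i^k\le\rho_i^{k+1}\le\tfrac12\rho_i^k
\hspace{1cm}\mbox{on }\Omega_{k+1}.
\end{equation}
\end{proposition}
{\bf Proof:} Let $C$ be the constant of Proposition \ref{prop-change} for $\theta_*$. Choose $\delta\le\frac12$
with $(1+C)\delta\le\eps$, and let $\Lambda_0$ be given by Corollary \ref{cor-repair} for $\theta$ and $\delta$.
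Choose $T$ so large that
\begin{equation}\label{eq-T}
(CbT)^N\;\le\;\frac{e^T}{2\Lambda_0} .
\end{equation}
Put $M=e^{bT}$, and let $R$ be the corresponding radius in Proposition \ref{prop-change}. The constant
$\Lambda$ is chosen last.

The chart of Lemma \ref{lemma-spheres} $ii)$ at $p$ is a $(4^{-n},1)$-system for $G_0$ if $\Lambda$ is large. We
take it as $u^0$.

Suppose that $u^k$ is given, and put $\Omega_k'=\Omega(2\cdot3^{-k-1})$. In each of the inclusions
$\Omega_{k+1}\subset\Omega_k'\subset\Omega_k$, the smaller set has $G_k$-distance at least $\Lambda r_1/24$ from
the complement of the larger one, because $e^T\ge3$. For large $\Lambda$, Lemma \ref{lemma-spheres} $ii)$
therefore lets us apply Corollary \ref{cor-repair}. We obtain an injective $(\theta_*,1)$-system for
$\Lambda_0^2G_k$ on $\Omega_k'$.

Next we apply Proposition \ref{prop-change} on $\Omega_k'$, with
\begin{displaymath}
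\nabla=\nabla^{t_k},\hspace{0.6cm}g=\Lambda_0^2G_k,\hspace{0.6cm}g'=\tfrac14G_{k+1},\hspace{0.6cm}
\Sigma'=\overline{\Omega}_{k+1} .
\end{displaymath}
The required inequalities between $g$ and $g'$ follow from Lemma \ref{lemma-spheres} $i)$ and (\ref{eq-T}). By
parts $ii)$ and $iii)$ of that lemma, the coefficients of $g_{t_{k+1}}$ in the charts for $g_{t_k}$ have
derivatives bounded by $C(T)$. After rescaling by $\Lambda\Lambda_0$, these charts restrict to $R$-flat charts for
$(g,g')$ if $\Lambda$ is large.

The resulting map $u^{k+1}$ is a $(\theta,\frac12)$-system for $G_{k+1}$ and $\nabla^{t_k}$ on $\Omega_{k+1}$.
The tensor $\nabla^{t_{k+1}}-\nabla^{t_k}$ has $G_{k+1}$-norm at most $C(T)/\Lambda\le\frac12$. So $u^{k+1}$ is a
$(\theta,1)$-system for $G_{k+1}$ and $\nabla^{t_{k+1}}$. The estimates of the two steps together give
(\ref{eq-tower}). None of the conditions on $\Lambda$ depends on $k$, $o$ or $p$. \hfill$\Box$ \\

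Let $d_k$ be the distance of $G_k$, and let $B_k(x,r)$ denote its open balls. By (\ref{eq-harnack}), Remark
\ref{rem-systems} $iii)$ and the inverse function theorem, there is $c_0>0$, depending only on $\theta$, such that
\begin{equation}\label{eq-box}
u^k\big(B_k(x,1)\big)\;\supset\;\big\{a\in\R^n\ \big|\ |a_i-u_i^k(x)|\le c_0\rho_i^k(x)\ \mbox{for all }i\big\}
\end{equation}
for all $x\in D$. From now on we take $\eps=c_0/4$. Summing (\ref{eq-tower}) gives
\begin{equation}\label{eq-tail}
|u_i^k-u_i^j|\;\le\;\tfrac12c_0\,\rho_i^j\hspace{1cm}\mbox{on }D\mbox{ for }k\ge j .
\end{equation}

\begin{lemma}\label{lemma-separate}
Let $x,x'\in D$ and $d_j(x,x')>2$. Then there is $i$ such that for all $k,l\ge j$
\begin{displaymath}
|u_i^k(x)-u_i^l(x')|\;\ge\;\tfrac12c_0\big(\rho_i^j(x)+\rho_i^j(x')\big).
\end{displaymath}
\end{lemma}
{\bf Proof:} The balls $B_j(x,1)$ and $B_j(x',1)$ are disjoint and $u^j$ is injective. So the two sets on the
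right of (\ref{eq-box}) are disjoint, which means that
$|u_i^j(x)-u_i^j(x')|\ge c_0(\rho_i^j(x)+\rho_i^j(x'))$ for some $i$. Now use (\ref{eq-tail}). \hfill$\Box$ \\

{\bf Proof of Theorem \ref{theo-main}:} The space $X$ is CAT($-1$) with boundary $S^n$, and $(\HH^2)^m$ has
hyperbolic rank $m$ by \cite{bus}. So $m\ge n$ is necessary. For the converse it suffices to treat $m=n$.

Use the upper half plane model, and define $f:D\times[1,\infty)\to(\HH^2)^n$ by
\begin{displaymath}
f(x,t)\;=\;\Big(\big(u_i^k(x),\rho_i^k(x)\big)\Big)_{i=1,\dots,n}\hspace{1cm}\mbox{for }t_k\le t<t_{k+1}.
\end{displaymath}
Each component is $\sqrt2$-Lipschitz in $x$ along paths in $(\Omega_k,G_k)$, because $|du_i^k|=\rho_i^k$ and
$|d\rho_i^k|\le\rho_i^k$. By (\ref{eq-tower}), $f(x,t_k)$ and $f(x,t_{k+1})$ are at bounded distance. Hence
\begin{equation}\label{eq-upper}
d\big(f(y),f(y')\big)\;\le\;C\,d(y,y')+C
\end{equation}
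on every convex subset of $X$ contained in the cone $D\times[1,\infty)$.

For the lower bound it suffices to consider $y=(x,t_k)$ and $y'=(x',t_l)$ with $k\le l$. Let $j\le k$ be the
largest index with $d_j(x,x')\le2$, and let $j=0$ if there is none. In both cases $d_j(x,x')\le C$. Joining $y$ to
$y'$ through the sphere of radius $t_j$ shows that
\begin{displaymath}
d(y,y')\;\le\;T(k+l-2j)+C .
\end{displaymath}
If $j=k$, then $\rho_1^l(x')\le C2^{-(l-k)}\rho_1^k(x)$. So $d(f(y),f(y'))\ge(l-k)\log2-C$.

If $j<k$, then $d_{j+1}(x,x')>2$. Let $i$ be given by Lemma \ref{lemma-separate} at the level $j+1$, and let $d$ be
the distance between the $i$-th components of $f(y)$ and $f(y')$. The distance formula in the upper half plane gives
\begin{displaymath}
e^{d/2}\;\ge\;\frac{|u_i^k(x)-u_i^l(x')|}{\sqrt{\rho_i^k(x)\rho_i^l(x')}}
\;\ge\;c_0\sqrt{\frac{\rho_i^{j+1}(x)\rho_i^{j+1}(x')}{\rho_i^k(x)\rho_i^l(x')}}
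\;\ge\;c_0\,2^{(k+l-2j-2)/2}.
\end{displaymath}
In both cases
\begin{equation}\label{eq-lower}
d\big(f(y),f(y')\big)\;\ge\;\frac{\log2}{T}\,d(y,y')-C .
\end{equation}

The constants in (\ref{eq-upper}) and (\ref{eq-lower}) do not depend on $o$ or $p$. Fix $x_0\in X$. By Lemma
\ref{lemma-spheres} $i)$, any given ball about $x_0$ lies in the cone $D\times[1,\infty)$ if $o$ is far enough from
$x_0$ and $p$ is the direction of $x_0$. So all these balls embed quasi-isometrically in $(\HH^2)^n$ with the same
constants. Compose the embeddings with isometries so that they agree at $x_0$. As $(\HH^2)^n$ is proper, a
subsequence converges pointwise on a countable net in $X$. The limit defines a quasi-isometric embedding of $X$.
\hfill$\Box$

\section{The boundary of $X$}\label{sec-boundary}

{\bf Proof of Theorem \ref{theo-box}:} Identify $\partial X$ with $S^n$ by the rays from $o$, and let $p$ be the
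given point. By (\ref{eq-tail}) the maps $u^k$ converge uniformly on $D$ to a continuous map $u$. It is injective by
Lemma \ref{lemma-separate}. Let $\Omega$ be the open $g_1$-ball about $p$ of radius $r_1/16$. For $x\in\Omega$ let
$P_k(x)$ be the box with center $u(x)$ and half sides $\frac12c_0\rho_i^k(x)$. We claim that
\begin{equation}\label{eq-balls}
P_k(x)\;\subset\;u\big(B_k(x,3)\big)\;\subset\;CP_k(x).
\end{equation}
The second inclusion follows from (\ref{eq-tail}), since $|du_i^k|=\rho_i^k\le e^3\rho_i^k(x)$ on $B_k(x,3)$. For the
first, note that $u(B_k(x,3))$ is open by invariance of domain. Its boundary consists of images of points at
$d_k$-distance $3$ from $x$, so it misses $P_k(x)$ by Lemma \ref{lemma-separate}. As $P_k(x)$ is connected and
contains $u(x)$, the inclusion follows.

Two points of a distance sphere are at bounded distance in $X$ if and only if they are at bounded distance in the
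sphere. So the Gromov product $(x\cdot x')_o$ equals $t_j$ up to a bounded error, where $j$ is the first index with
$d_j(x,x')\ge3$. Consequently there is $k_0$ such that every visual ball in $\Omega$ with center $x$ lies between
$B_{k+k_0}(x,3)$ and $B_k(x,3)$ for some $k$, or between $B_{k_0}(x,3)$ and $\Omega$. This also holds for the visual
metrics of the original metric of $X$, which are quasisymmetrically equivalent to those of the smoothed one. The theorem
now follows from (\ref{eq-balls}) and the bound $\rho_i^{k+1}\ge c\rho_i^k$. \hfill$\Box$

\section{Hyperbolic groups}\label{sec-groups}

Let $Y$ be a symmetric space of noncompact type of rank at most $n$. We use two of its properties.

First, there is $h$ such that a $1$-separated subset of a ball of radius $r$ has at most $Ce^{hr}$ points.

Second, there are $c_Y>0$ and smooth $1$-Lipschitz maps $\phi_s:Y\to Y$, $s\ge0$, that move each point by $s$ and
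multiply $(n+1)$-dimensional volume by at most $e^{-c_Ys}$. Indeed, identify $Y$ with the group $NA$ of an Iwasawa
decomposition, and let $\phi_s$ be right multiplication by $\exp(sH)$, where $H$ is a unit vector in the open positive
chamber. The singular values of $d\phi_s$ are $1$, at most $n$ times, and the numbers $e^{-s\alpha(H)}$ for the positive
roots $\alpha$.

By \cite[Section 19]{js} there is a closed $n$-dimensional simplicial pseudomanifold $L$ that is flag and has no induced
cycle of length four. Let $W$ be its right-angled Coxeter group and $\Delta$ the Davis complex. This is a CAT(0) cube
complex of dimension $n+1$ with vertex set $W$ \cite{d}. Each $n$-cube of $\Delta$ is a face of exactly two
$(n+1)$-cubes.

For even $q\ge4$ let $G$ be the graph product of groups $\Z/q$ over the $1$-skeleton of $L$. We give it the word metric
defined by all nontrivial elements of the vertex groups. The group $G$ is hyperbolic \cite{m}. It is virtually torsion free
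and acts geometrically on a CAT(0) building of dimension $n+1$ \cite[Chapter 18]{d}. It also contains a copy of $W$. The top
cubes of $\Delta$ give a nonzero class in $H_{n+1}(\,\cdot\,;\Z/2)$ for each torsion free subgroup of finite index in $W$.
So $G$ has virtual cohomological dimension $n+1$, and $\dim\partial G=n$ by \cite{bem}.

\begin{lemma}\label{lemma-random}
There is a random $1$-Lipschitz map $\iota:W\to G$ such that for all $w,w'\in W$ with $|w'|\ge|w|$ and all $g\in G$
\begin{displaymath}
\mathbb{P}\big(\iota(w')=g\ \big|\ \iota(w)\big)\;\le\;(q-1)^{-|w^{-1}w'|/2}.
\end{displaymath}
\end{lemma}
{\bf Proof:} Label the hyperplanes of $\Delta$ by independent uniform elements of $\{1,\dots,q-1\}$. For a reduced word
$w=s_1\cdots s_k$ put $\iota(w)=s_1^{e_1}\cdots s_k^{e_k}$. Here $e_j$ is the label of the hyperplane crossed by the
$j$-th letter, and on the right $s_j$ is the generator of the corresponding group $\Z/q$. Reduced words for $w$ differ by
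commutations, so $\iota$ is well defined. It maps adjacent vertices to adjacent vertices.

By the normal form theorem for graph products, $\iota(w)$ determines the labels of the hyperplanes separating $w$ from
$1$, and it depends on no others. The number of hyperplanes that separate $1$ from $w'$ but not from $w$ is
$\frac12(|w'|-|w|+|w^{-1}w'|)\ge\frac12|w^{-1}w'|$. Their labels are independent of $\iota(w)$ and are determined by
$\iota(w')$. \hfill$\Box$ \\

{\bf Proof of Theorem \ref{theo-groups}:} For $R\ge1$ let $\Delta_R$ be the union of the $(n+1)$-cubes that meet the ball
$B(1,R)\subset\Delta$, and let $V$ be its vertex set. There is $v$, depending only on $L$, such that $\Delta_R$ has at
most $e^{vR}$ cubes of all dimensions. Put $\lambda=(n+3)v/c_Y$, and choose an even $q\ge4$ with
\begin{displaymath}
\tfrac14\log(q-1)\;>\;2v+3h\lambda .
\end{displaymath}
Suppose that $f:G\to Y$ is a coarse embedding. From now on $C$ may depend on $f$, but not on $R$. The map $f$ is
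Lipschitz, and the preimage of a ball of radius $r$ has at most $Ce^{hr}$ elements.

By Lemma \ref{lemma-random}, the probability that some $w,w'\in V$ with $|w^{-1}w'|\ge R/2$ have
$d(f\iota(w),f\iota(w'))\le3\lambda R$ is at most
\begin{displaymath}
C\,e^{2vR}\,e^{3h\lambda R}\,(q-1)^{-R/4}.
\end{displaymath}
This is less than $1$ for large $R$. Fix $\iota$ for which there is no such pair.

We use barycenters in complete CAT(0) spaces. They are $1$-Lipschitz with respect to the $L^1$-Wasserstein distance
\cite{st}. Taking barycenters with multilinear weights, extend $f\circ\iota$ to a map $F:\Delta_R\to Y$ that is
$C$-Lipschitz on each cube. Put $F'=\phi_{\lambda R}\circ F$. The image of each cube under $F'$ has diameter at most a
constant $C_1$, and the $(n+1)$-dimensional Hausdorff measure satisfies
\begin{equation}\label{eq-small}
\mathcal{H}^{n+1}\big(F'(\Delta_R)\big)\;\le\;Ce^{vR-c_Y\lambda R}\;=\;Ce^{-(n+2)vR}.
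\end{equation}

For $x\in F'(\Delta_R)$ give each $w\in V$ the weight $\max\{0,\,C_1+1-d(x,F'(w))\}$. These weights are $1$-Lipschitz in
$x$, and their sum is at least $1$. Let $P(x)\in\Delta$ be the barycenter of the normalized weights. Then $P$ is Lipschitz
with constant at most $CRe^{vR}$. By (\ref{eq-small}),
\begin{equation}\label{eq-smaller}
\mathcal{H}^{n+1}\big(PF'(\Delta_R)\big)\;\le\;CR^{n+1}e^{-vR}.
\end{equation}

Let $y\in\Delta_R$ lie in a cube with vertex $w_0$. If $w$ has positive weight at $F'(y)$, then for large $R$
\begin{displaymath}
d\big(F(w),F(w_0)\big)\;\le\;2\lambda R+2C_1+1\;\le\;3\lambda R ,
\end{displaymath}
and so $d(w,w_0)\le|w^{-1}w_0|<R/2$. It follows that $d(PF'(y),y)\le R/2+\sqrt{n+1}$.

Regard $\Delta_R$ as a chain modulo $2$. Its boundary lies outside $B(1,R)$. For large $R$, the geodesic homotopy from the
inclusion to $PF'$ keeps this boundary outside $B(1,R/4)$. Let $z$ be an interior point of an $(n+1)$-cube at $1$. Then the
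image of the chain $\Delta_R$ under $PF'$ represents the nonzero class of $H_{n+1}(\Delta,\Delta\setminus\{z\};\Z/2)$. Hence
$PF'(\Delta_R)$ contains this cube, which has volume $1$. For large $R$ this contradicts (\ref{eq-smaller}). \hfill$\Box$

\end{document}
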